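\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\m}{\mathfrak m}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\LC}{LC}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dv}{div}

\begin{document}
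\title[Finiteness of B-representations in arbitrary characteristic]{On finiteness of {\bf B}-representations in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the crepant birational automorphisms of a proper log canonical pair with a log resolution act on the log canonical ring through a finite group. The dimension and the characteristic are arbitrary, and no semi-ampleness is assumed. The resolution is not needed if the pair is sharply $F$-pure, or if it has dimension $n$ and Kodaira dimension at least $n-3$. These results come from a finiteness theorem for logarithmic pluricanonical forms which holds for every function field.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

We fix an algebraically closed field $k$ of characteristic $p\ge 0$. By a theorem of Nakamura, Ueno and Deligne, the birational automorphisms of a smooth complex projective variety act on its pluricanonical forms through a finite group (cf. \cite[14.10]{Ueno75}). The version for pairs was introduced by O. Fujino \cite{Fujino00}. It is the finiteness statement needed to glue sections on semi-log canonical pairs. For complex projective log canonical pairs it was proved by Gongyo \cite{Gongyo13} when $K_X+\Delta\sim_{\mathbb Q}0$, and by Fujino--Gongyo \cite{FG14} and Hacon--Xu \cite[1.2]{HX16} when $K_X+\Delta$ is semi-ample. These proofs rest on integration and Hodge theory. In positive characteristic, the best result for pairs that we know of is due to S. Qin \cite{Qin26}, and concerns surfaces with $K_X+\Delta$ nef and $p>42$. We use the following terminology.

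\begin{definition}
A \emph{pair} $(X,\Delta)$ consists of a proper normal variety $X$ over $k$ and an $\mathbb R$-divisor $\Delta$, not necessarily effective, such that $K_X+\Delta$ is $\mathbb R$-Cartier. It is \emph{log canonical} if every prime divisor over $X$ has non-negative log discrepancy. The group $\Bir(X,\Delta)$ consists of the birational self-maps of $X$ which preserve all log discrepancies. It acts on
$$R_m=H^0(X,\cO_X(\lfloor m(K_X+\Delta)\rfloor)),$$
viewed as the space of rational $m$-canonical forms $\omega$ with $\dv\omega+m\Delta\ge0$. This action is the {\bf B}-\emph{representation}. We write $\kappa(X,\Delta)$ for the largest dimension of the image of $X$ under the maps given by the $R_m$.
\end{definition}

Our first aim is to remove from \cite[1.2]{HX16} the assumptions on the characteristic and on the positivity of $K_X+\Delta$.

\begin{theorem}\label{t-main}
Let $(X,\Delta)$ be a log canonical pair over $k$. Assume one of the following.
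\begin{enumerate}
\item $(X,\Delta)$ has a log resolution.
\item $\kappa(X,\Delta)\ge\dim X-3$.
\item $\Delta\ge0$, $p>0$ and $(X,\Delta)$ is sharply $F$-pure.
\item $(X,\Delta)$ is log smooth outside an effective ample Cartier divisor $H$, and $(X,\Delta+\epsilon H)$ is log canonical for some $\epsilon>0$.
\end{enumerate}
Then $\Bir(X,\Delta)$ acts on the ring $\bigoplus_{m\ge0}R_m$ through a finite group. In particular, all the {\bf B}-representations of $(X,\Delta)$ have finite image.
\end{theorem}

\begin{rmk}
The theorem applies to every log canonical pair if $p=0$ or $\dim X\le3$. Over $\mathbb C$, Fujino and J. Xu \cite{FX25} replaced semi-ampleness by the existence of a good minimal model, and the existence of such models has been announced in \cite{OAI26}. The main novelty of \eqref{t-main} is therefore in positive characteristic. Our proof does not use the minimal model program in any characteristic.
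\end{rmk}

We deduce \eqref{t-main} from a statement in which no model appears. Let $K/k$ be a function field of dimension $n$, and let $\omega_K^m=(\Omega^n_{K/k})^{\otimes m}$. A \emph{symbol} is a nonzero form
$$d\log y=\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_n}{y_n},\qquad y_i\in K^*.$$
We call $\omega\in\omega_K^m$ \emph{logarithmic} if for every valuation ring $\cO_v\supset k$ of $K$ there is a symbol $\theta$ with $\omega/\theta^m\in\cO_v$.

\begin{theorem}\label{t-field}
Let $V\subset\omega_K^m$ be a finite dimensional $k$-vector space of logarithmic forms. If a subgroup $\Gamma\subset\Aut(K/k)$ preserves $V$, then its image in $\GL(V)$ is finite.
\end{theorem}

The next consequence was obtained in \cite[1.7]{FX25} over $\mathbb C$, for divisible $m$, assuming the existence of a good minimal model.

\begin{corollary}\label{c-open}
Let $D$ be a reduced simple normal crossing divisor on a smooth proper variety $X$ over $k$. Then the group of proper birational self-maps of $X\setminus D$ acts on each $H^0(X,\cO_X(m(K_X+D)))$ through a finite group.
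\end{corollary}

\begin{rmk}
We do not prove \eqref{t-main} for every log canonical pair when $p>0$ and $\kappa(X,\Delta)\le\dim X-4$. By \eqref{t-field}, the only missing point is that the elements of $R_m$ are logarithmic. This would follow from log resolution, or from its local version along valuations. We do not use the recent announcements on resolution discussed in \cite{Report26}.

Log canonicity cannot be dropped, as one sees from the action of $\mathbb G_m$ on $(\mathbb P^1,(1-\epsilon)[0]+(1+\epsilon)[\infty])$ for rational $\epsilon>0$. Nor can $k$ be replaced by a separably closed field $F$. If $p\ge5$ and $t\in F\setminus F^p$, the projective closure of $y^p=x+tx^p$ is a regular curve with very ample canonical sheaf and infinitely many translations.
\end{rmk}

\section{Valuation theoretic construction}

Let $\Val(K)$ be the set of valuations of $K/k$ of any rank, including the trivial one. We write $\cO_v$, $\m_v$ and $k(v)$ for the valuation ring, its maximal ideal and its residue field, and $\dim v$ for the transcendence degree of $k(v)/k$. We call $v$ \emph{Abhyankar} if its rational rank is $n-\dim v$. The valuations with $\dim v=n-1$ are the \emph{prime divisors} of $K$.

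We give $\Val(K)$ the constructible topology, which is generated by the sets $\{v: f\in\cO_v\}$ and their complements. It is compact and Hausdorff. The valuations centered in a given locally closed subset of a model of $K$ form an open and closed set.

Put
$$\Lambda_v^m=\bigcup_\theta\cO_v\theta^m\subset\omega^m_K,\qquad \Lambda_v=\Lambda^1_v,$$
where $\theta$ runs over the symbols. This is an $\cO_v$-module, since the modules in the union are totally ordered by inclusion. These modules underlie the K\"ahler seminorms of \cite{Temkin16,Hubner20}. A form is logarithmic exactly when it lies in every $\Lambda^m_v$.

Let $W\neq0$ be a finite dimensional space of logarithmic forms. Its set of \emph{lc places} is
$$\LC(W)=\{v: W\not\subset\m_v\Lambda_v^m\}.$$
It is closed, because $W\subset\m_v\theta^m$ is an open condition for each $\theta$. We call $W$ \emph{klt} if its only lc place is the trivial valuation. If $\omega\in\Lambda_v^m\setminus\m_v\Lambda_v^m$, then $\Lambda_v^m=\cO_v\omega$ and $\Lambda_v$ is generated by one symbol.

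\begin{lemma}\label{l-snc}
Let $D$ be a reduced simple normal crossing divisor on a smooth model $U$ of $K$. Let $v$ have center $z\in U$, and let $\tau$ generate $\omega_U(D)$ at $z$. Then $\tau\in\Lambda_v$. Moreover $\tau\in\m_v\Lambda_v$, unless $z$ is the generic point of a stratum of $(U,D)$. Here $U$ itself counts as a stratum.
\end{lemma}
\begin{proof}
Choose regular parameters $t_1,\dots,t_c$ at $z$ such that $D=\{t_1\cdots t_r=0\}$, and units $t_{c+1},\dots,t_n$ lifting a separating transcendence basis of $k(z)/k$. Up to a unit, $\tau=t_{r+1}\cdots t_c\,d\log t$.
\end{proof}

\begin{lemma}\label{l-mono}
If $\Lambda_v=\cO_v\,d\log y$, then $v$ is monomial on $k[y_1,\dots,y_n]$. In particular $v$ is Abhyankar, and the $v(y_i)$ span its value group over $\mathbb Q$.
\end{lemma}
\begin{proof}
Let $\delta_i=y_i\,\partial/\partial y_i$. For $f\in K^*$, the form $(\delta_if/f)\,d\log y$ is a symbol or zero, so $v(\delta_if)\ge v(f)$.

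Let $P\in k[y]$. If $p=0$, each term of $P$ is obtained from $P$ by applying an element of $k[\delta_1,\dots,\delta_n]$. Hence $v(P)$ is the least value of a term. If $p>0$, the same holds for the summands of $P=\sum_{0\le J_i<p}y^JP_J^p$, and we conclude by induction on $\deg P$. Finally, monomial valuations are Abhyankar and $K/k(y)$ is finite.
\end{proof}

\begin{construction}[cf. \cite{Gunther16} for $p=0$]\label{c-res}
Let $v$ be Abhyankar of rational rank $r$. By \cite[1.1]{KK05}, given finitely many nonzero elements of $\cO_v$, there is a smooth model $U$ on which $v$ has a center $z$ of codimension $r$, and there are regular parameters $t_1,\dots,t_r$ at $z$ such that each given element is a unit of $\cO_{U,z}$ times a monomial in the $t_i$. Including $r$ elements with independent values, we may assume that the $v(t_i)$ are independent over $\mathbb Q$.

Every nonzero $f\in\cO_{U,z}$ is a finite sum $\sum u_Jt^J$, with units $u_J$ and distinct exponents $J$. Exactly one term has least value. So the value group is $\bigoplus\Z v(t_i)$, and $k(v)=k(z)$. Add units $t_{r+1},\dots,t_n$ lifting a separating transcendence basis of $k(z)$, and let $\delta_i=t_i\,\partial/\partial t_i$. If $ut^J$ is the term of least value in $f$, then $\delta_if/f\in\cO_v$. Its residue is $J_i$ for $i\le r$, and $\bar\delta_i\bar u/\bar u$ for $i>r$. It follows that
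$$\Lambda_v=\cO_v\,d\log t .$$
For a prime divisor $E$, this says that $\Lambda_E^m=\{\omega:\ord_E\omega\ge-m\}$.

Define the \emph{residue} $\res_v:\Lambda^m_v\to\omega^m_{k(v)}$ by
$$\res_v\big(f(d\log t)^m\big)=\bar f\,(d\log\bar t_{r+1}\wedge\dots\wedge d\log\bar t_n)^m.$$
Its kernel is $\m_v\Lambda_v^m$. If $y_1,\dots,y_r\in K^*$ and $y_{r+1},\dots,y_n\in\cO_v^*$, then the matrix $(\delta_iy_j/y_j)$ is block triangular modulo $\m_v$. Hence
\begin{equation}\label{e-res}
\res_v(d\log y)=\det\big(v(y_1),\dots,v(y_r)\big)\;d\log\bar y_{r+1}\wedge\dots\wedge d\log\bar y_n, \tag{$*$}
\end{equation}
where the determinant is taken in the basis $v(t_1),\dots,v(t_r)$. Thus $\res_v$ is independent of all choices when $m$ is even.

Finally, given $0\ne\omega\in\omega_K^m$, we may arrange that
$$\omega=u\,t_1^{J_1}\cdots t_r^{J_r}(d\log t)^m,\qquad u\in\cO_{U,z}^*,\quad J_i\in\Z.$$
Indeed, choose a generator $d\log y$ of $\Lambda_v$. Repeat the construction, including the $y_i$ and $\omega/(d\log y)^m$, or their inverses, among the given elements. Then $d\log y/d\log t$ lies in $\cO_{U,z}$ and has value $0$, so it is a unit.
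\end{construction}

\begin{lemma}\label{l-res}
Let $v$ be Abhyankar, let $\bar w\in\Val(k(v))$, and let $w\in\Val(K)$ be the composite valuation. Then $\res_v(\Lambda_w^m)\subset\Lambda^m_{\bar w}$. In particular, residues of logarithmic forms are logarithmic.
\end{lemma}
\begin{proof}
A monomial substitution by a matrix in $\GL_n(\Z)$ changes a symbol $d\log y$ only by a sign. After such a substitution, $y_{r+1},\dots,y_n\in\cO_v^*$. By \eqref{e-res}, the residue of a symbol is therefore zero or an integer multiple of a symbol. The lemma follows because $\cO_w$ maps to $\cO_{\bar w}$.
\end{proof}

The next result replaces the use of minimal lc centers in \cite{Fujino00,FG14}. Residues along strata also appear as birational invariants in \cite{CLKT23}.

\begin{prop}\label{p-finite}
Let $m$ be even, and let $0\neq W\subset V\subset\omega_K^m$ be finite dimensional spaces of logarithmic forms. Let $d=\min\{\dim v: v\in\LC(W)\}$. Then the pairs
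$$\big(k(v),\ \res_v:V\to\omega^m_{k(v)}\big),\qquad v\in\LC(W),\quad\dim v=d,$$
fall into finitely many classes under $k$-isomorphisms of the fields $k(v)$.
\end{prop}
\begin{proof}
Let $v\in\LC(W)$, and let $\omega\in W$ generate $\Lambda^m_v$. By \eqref{l-mono}, $v$ is Abhyankar. Apply \eqref{c-res} to $\omega$ and to a basis of $V/\omega\subset\cO_v$. After shrinking, $v$ is centered on a smooth model $U$ with \'etale coordinates $t_1,\dots,t_n$ such that $\omega/(d\log t)^m$ is invertible and $V/\omega\subset\cO(U)$. Since $\LC(W)$ is compact, finitely many such models carry centers of all lc places of $W$. Fix one of them, and let $D=\{t_1\cdots t_n=0\}$.

Let $v'\in\LC(W)$ be centered on $U$, with $\dim v'=d$. Then $d\log t$ generates $\Lambda_{v'}$. By \eqref{l-snc}, the center of $v'$ is the generic point of a stratum $Z$, cut out by $t_i$ for $i\in I$, say. A monomial valuation along $Z$ with independent weights lies in $\LC(W)$ and has residue field $k(Z)$, by the computation in \eqref{c-res}. Thus $d\le\dim Z\le\dim v'=d$, so $v'$ has rational rank $|I|$. By \eqref{l-mono}, the values $v'(t_i)$, $i\in I$, are independent. Hence $k(v')=k(Z)$, and $\res_{v'}|_V$ is the Poincar\'e residue along $Z$. There are only finitely many strata.
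\end{proof}

\section{Finiteness of {\bf B}-representations}

This section is devoted to \eqref{t-field}. We argue by induction on $n$, the case $n=0$ being trivial. Products of spaces of forms will mean the spans of the products of their elements. An automorphism which is trivial on $V\cdot V$ acts on $V$ by $\pm1$, so we may assume that $m$ is even.

After passing to a subgroup of finite index, the Zariski closure $G$ of the image of $\Gamma$ in $\GL(V)$ is connected. Every subgroup of finite index in $\Gamma$ then has dense image in $G$. Suppose that $G\ne1$, and consider the nonzero $\Gamma$-invariant space
$$W=\sum_{g\in\Gamma}(g-1)V.$$

We claim that $W$ is klt. Otherwise, choose $v\in\LC(W)$ of least dimension $d<n$. For $g\in\Gamma$, the pair $(k(v),\res_v\circ g)$ is isomorphic to the pair attached to the lc place $g^{-1}v$. By \eqref{p-finite}, there is a subgroup $\Gamma'$ of finite index such that every $g\in\Gamma'$ satisfies
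$$\res_v\circ g=h\circ\res_v\quad\text{on }V,\qquad\text{for some }h\in\Aut(k(v)/k).$$
By \eqref{l-res} and induction, $\Gamma'$ acts on $V/\ker(\res_v|_V)\cong\res_v(V)$ through a finite group. So $\res_v\circ g=\res_v$ on a subgroup of finite index, and hence on all of $G$. This means that $\res_v(W)=0$, contrary to $v\in\LC(W)$.

Thus $W$ is klt, and therefore so is $W\cdot V$. An automorphism which is trivial on both of these spaces is trivial on $V$. We have reduced \eqref{t-field} to the following statement.

\begin{theorem}\label{t-klt}
If $W\subset\omega^m_K$ is klt and $\Gamma\subset\Aut(K/k)$ preserves $W$, then $\Gamma$ has finite image in $\GL(W)$.
\end{theorem}

Fix a basis $\omega_1,\dots,\omega_r$ of $W$, and let $\rho(g)=(M_{ij})$ be given by $g\omega_j=\sum_iM_{ij}\omega_i$. We will bound both the degree and the size of the $M_{ij}$. For a prime divisor $E$, put
$$a(E)=1+\tfrac1m\min_j\ord_E\omega_j>0,\qquad\cE_c=\{E: a(E)\le c\}.$$
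The function $a$ is $\Gamma$-invariant.

\begin{lemma}\label{l-acc}
Every nontrivial accumulation point of $\cE_c$ in $\Val(K)$ belongs to $\cE_{c-1}$.
\end{lemma}
\begin{proof}
We first show that each $h\in K^*$ has bounded order along $\cE_c$. Suppose that $h\in\m_v$. Then $\sqrt{h\cO_v}$ is the maximal ideal of a nontrivial valuation ring containing $\cO_v$. Since $W$ is klt, there are a symbol $\theta$ and $N>0$ with $(\omega_j/\theta^m)^N\in h\cO_v$ for all $j$. This is an open condition on the compact set $\{v: h\in\m_v\}$, so one $N$ works for all such $v$. As $\ord_E\theta\ge-1$, we get $\ord_Eh\le Nm\,a(E)$ for all $E$. The same applies to $1/h$. Taking $h=\alpha^m/\omega_j$, we see that each nonzero $\alpha\in\omega_K$ also has bounded order along $\cE_c$.

Let $v$ be a nontrivial accumulation point, and suppose that $\dim v\le n-2$. Since $k$ is perfect, $\dim\Omega_{k(v)/k}\le n-2$. So $\Omega_{\cO_v/k}\otimes k(v)$ is spanned by $d\m_v$ and $n-2$ further elements. If $x,y\in\m_v$ and $y=xz$ with $z\in\cO_v$, then $dx\wedge dy=x\,dx\wedge dz$. Therefore
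$$\Omega^n_{\cO_v/k}=\m_v\Omega^n_{\cO_v/k}.$$
Fix a nonzero $\alpha$ in the image of this module in $\omega_K$. For every $s$ we can write
$$\alpha=f_1\cdots f_s\,dx_1\wedge\dots\wedge dx_n,\qquad f_i\in\m_v,\quad x_i\in\cO_v.$$
Then $\ord_E\alpha\ge s$ for all $E$ near $v$, which is a contradiction.

Hence $v$ is a prime divisor $Z$. Choose a smooth model $U$ on which $Z=\{t=0\}$ is smooth, $\tau$ generates $\omega_U(Z)$, and $W\subset t^{ma(Z)}\cO(U)\tau^m$. Some $E\in\cE_c$ other than $Z$ is centered in $Z$, necessarily at a non-generic point. By \eqref{l-snc} we have $\ord_E\tau\ge0$, so $c\ge a(E)\ge1+a(Z)$.
\end{proof}

Fix a normal projective model $X$ of $K$ with a very ample sheaf $\cO_X(1)$. We now make $\Gamma$ act by isomorphisms in codimension one. The description of such actions by invariant sets of divisors goes back to \cite{CC19}.

\begin{prop}\label{p-model}
There are a smooth quasi-projective model $U$ of $K$, whose prime divisors are permuted by $\Gamma$, and a homomorphism $\delta:\Cl(U)\to\Z$ with the following property. For every divisor $D$ on $U$ there is a nonzero rational section $s$ of $\cO_X(\delta(D))$ such that
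$$s\cdot H^0(U,D)\subset H^0(X,\cO_X(\delta(D))).$$
\end{prop}
\begin{proof}
Let $X^0\subset X$ be a smooth dense open set on which $W$ generates $\omega_X^m$. The elements of $\cE_1$ centered in $X^0$ are exactly the prime divisors on $X^0$. Since $\cE_0=\emptyset$, those centered in $X\setminus X^0$ have no accumulation point by \eqref{l-acc}, so they are finite in number. Thus $\cE_1$ differs by a finite set from the set of prime divisors on $X$.

Let $F$ be a prime divisor on $X$ which is not in $\cE_1$. Start with the compact set $\overline{\Gamma F}\subset\Val(K)$ and pass repeatedly to the set of accumulation points. By \eqref{l-acc} we reach the empty set in finitely many steps. The last nonempty set $S_F$ is finite and $\Gamma$-invariant. It consists of prime divisors and possibly the trivial valuation.

Let $\cD$ be the union of $\cE_1$ with the prime divisors in the finitely many sets $S_F$. Choose a normal projective model $X'\to X$ on which all elements of $\cD$ are divisors. Remove its singular locus and the finitely many prime divisors which are not in $\cD$, and call the result $U$. Its prime divisors form the $\Gamma$-invariant set $\cD$.

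The valuations centered on $U$ form an open set containing each $S_F$, so this set meets $\Gamma F$. Thus, for every prime divisor $F$ on $X$, we may choose $g_F\in\Gamma$ such that $g_FF$ is centered on $U$. We take $g_F=1$ if $F\in\cD$. Since divisors on $U$ are Cartier, we can define
$$\widetilde D=\sum_{F\subset X}\ord_{g_FF}(g_FD)\cdot F.$$
The map $D\mapsto\widetilde D$ is additive, preserves effectivity, and sends $\dv_Uf$ to $\dv_Xf$. So $\delta(D)=\deg\widetilde D$ is defined on $\Cl(U)$, and $H^0(U,D)\subset H^0(X,\widetilde D)$.

Suppose that $0\ne f\in H^0(U,D)$. Then $\widetilde D+\dv_Xf$ is effective of degree $\delta(D)$. A projective variety of degree $e$ is cut out set-theoretically by forms of degree $e$. Applying this to each component, we find a nonzero $Q\in H^0(X,\cO_X(\delta(D)))$ with $\dv Q\ge\widetilde D+\dv_Xf$. Take $s=Q/f$.
\end{proof}

\begin{prop}\label{p-degree}
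There is a finitely generated subfield $k_0\subset k$ over which the entries of the matrices $\rho(g)$, $g\in\Gamma$, are algebraic of bounded degree.
\end{prop}
\begin{proof}
Choose generators $x_i$ of $K/k$ with $dx=dx_1\wedge\dots\wedge dx_n\neq0$. Choose a divisor $H\ge0$ on $U$ such that $H^0(U,H)$ contains the $x_i$ and the functions $\omega_j/(dx)^m$. Below, ``bounded'' means bounded independently of $g$.

\smallskip\noindent\emph{Step 1. Divisor classes.}
Let $\pi:Y\to X'$ be an alteration with $Y$ smooth and projective (cf. \cite[4.1]{dJ96}), and let $b$ be its degree. The image of $\pi_*:\Pic(Y)\to\Cl(U)$ contains $b\Cl(U)$. The subgroup $C=\pi_*\Pic^0(Y)$ is divisible, and the N\'eron--Severi group of $Y$ is finitely generated. Hence $C$ is the largest divisible subgroup of $\Cl(U)$. In particular, $C$ is $\Gamma$-invariant and $\delta(C)=0$.

Choose divisors $L_1,\dots,L_l$ on $U$ which generate $\pi_*\Pic(Y)/C$. Choose a finitely generated field $k_0$ over which $X$, $\cO_X(1)$, $U$, the $L_i$ and the $\omega_j$ are defined, and let $K_0\subset K$ be the corresponding function field over $k_0$. Choose $A\ge0$ on $Y$ so ample that $|A+P|\neq\emptyset$ for all $P\in\Pic^0(Y)$. Put
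$$H'=b(H+\pi_*A),\qquad e=\delta(H').$$

Let $g\in\Gamma$. Since $g^{-1}H'\in b\Cl(U)$, there are $L\in\sum\Z L_i$ and $P\in\Pic^0(Y)$ with $gL\sim H'+\pi_*P$. Then $\delta(gL)=e$, and $gL-H$ is linearly equivalent to an effective divisor. By \eqref{p-model}, there are $f\in K^*$ and a nonzero rational section $s$ of $\cO_X(e)$ such that
\begin{equation}\label{e-sand}
f\cdot H^0(U,H)\subset gH^0(U,L),\qquad s\cdot gH^0(U,L)\subset H^0(X,\cO_X(e)). \tag{$**$}
\end{equation}

\smallskip\noindent\emph{Step 2. Equations over $k_0$.}
The space $H^0(U,L)$ has a basis $\ell_0,\dots,\ell_N$ in $K_0$, and $N$ is bounded by \eqref{e-sand}. Put $z_i=\ell_i/\ell_0$ and $w_i=gz_i$. By \eqref{e-sand}, $w_i=b_i/b_0$ with $b_i\in H^0(X,\cO_X(e))$. Also, the elements of $H^0(U,H)$ are quotients of affine linear functions of $w$, with a common denominator.

It follows that $K=k(w)=k(z)$, and that the variety $Z\subset\mathbb A^N$ with generic point $z$, or equivalently $w$, has degree at most $e^n\deg X$. So $Z$ is cut out set-theoretically by polynomials of bounded degree. They can be chosen over $k_0$, because $z_i\in K_0$.

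It also follows that every $g\omega_j\in W$ can be written as $P_j(w,dw)/Q(w)$. Here $Q$ is a polynomial and $P_j$ is a polynomial section of $(\Omega^n_{\mathbb A^N})^{\otimes m}$, both of degree at most $2mn+1$. Applying $g^{-1}$ gives
$$P_j(z,dz)=Q(z)\,\omega_j,\qquad Q(z)\ne0.$$
These equations are linear in $(P_1,\dots,P_r,Q)$ and defined over $k_0$. Expanding the coefficients in a $k_0$-basis of $k$ and taking a suitable component, we may assume that $P_j$ and $Q$ have coefficients in $k_0$.

\smallskip\noindent\emph{Step 3. Elimination.}
Let $S$ be the set of matrices $M$ for which there exist sections $b_0\ne0,b_1,\dots,b_N$ of $\cO_X(e)$ such that $w'=(b_i/b_0)$ satisfies the equations of $Z$, and
$$\operatorname{rank}dw'=n,\qquad Q(w')\ne0,\qquad P_j(w',dw')=Q(w')\sum_iM_{ij}\omega_i.$$
Then $\rho(g)\in S$. The conditions involve boundedly many polynomials over $k_0$, of bounded degree, in boundedly many variables. By elimination of quantifiers, $S$ is a constructible set defined by polynomials over $k_0$ of bounded degree.

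We claim that $S$ is finite. Otherwise it has a point $M$ over an algebraically closed field $k'\supset k$ with an entry transcendental over $k$. The corresponding $w'$ defines a $k$-embedding $\phi$ of $K$ into the function field of $X_{k'}$, with $\phi(z)=w'$ and $\phi\omega_j=\sum M_{ij}\omega_i$. There is an absolute value on $k'$, trivial on $k$, for which that entry has absolute value greater than $1$. This contradicts \eqref{l-bound} below.

Each coordinate projection of $S$ is thus a finite subset of $\mathbb A^1$, defined by polynomials over $k_0$ of bounded degree. Each of its points is a root of one of these polynomials which is not identically zero. The proposition follows.
\end{proof}

\begin{proof}[Proof of \eqref{t-klt}]
Enlarge $k_0$ so that it contains the finite set $\Sigma$ of \eqref{l-bound}.

Suppose that $p>0$. Let $T$ be a normal projective variety over $\mathbb F_p$ with function field $k_0$, and let $B$ be the sum of the polar divisors of the nonzero elements of $\Sigma$. Let $d$ be the bound in \eqref{p-degree}, and let $\alpha$ be an entry of some $\rho(g)$. Apply \eqref{l-bound} to all extensions to $k$ of the absolute values given by prime divisors of $T$. This bounds all conjugates of $\alpha$, and shows that the coefficients of its minimal polynomial lie in $H^0(T,\cO_T(dB))$. This is a finite set, so there are only finitely many possibilities for $\alpha$.

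If $p=0$, we finish with the classical integration argument (cf. \cite[\S14]{Ueno75}). Let $\lambda$ be an eigenvalue of $\rho(g)$. Applying \eqref{l-bound} to the powers of $g$, we get $|\lambda|\le1$ for every non-archimedean absolute value on $k$. Hence $\lambda$ is an algebraic integer. Choose a finitely generated field over which $W$, $g$, $\lambda$ and a log resolution of the divisors of the $\omega_j$ are defined, and embed it in $\mathbb C$ in any way. As $W$ is klt, $\int|\omega|^{2/m}$ is finite on $W_{\mathbb C}$. This function is continuous, homogeneous, positive away from $0$, and invariant under $g$. So $\rho(g)$ is semi-simple and $|\lambda|=1$. By Kronecker's theorem, $\lambda$ is a root of unity, and by \eqref{p-degree} its order is bounded. Thus $\rho(\Gamma)$ has finite exponent, and it is finite by Burnside's theorem.
\end{proof}

It remains to prove the estimate used above.

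\begin{lemma}\label{l-bound}
Let $\omega_1,\dots,\omega_r\in\omega_K^m$ be logarithmic and linearly independent over $k$. There is a finite set $\Sigma\subset k$ with the following property. Let $k'\supset k$ be a field with a non-archimedean absolute value, and let $K'$ be the fraction field of $K\otimes_kk'$. Let $\phi:K\to K'$ be a $k$-embedding such that
$$\phi\omega_j=\sum_iM_{ij}\omega_i\quad\text{in }(\Omega^n_{K'/k'})^{\otimes m},\qquad M_{ij}\in k'.$$
Then $|M_{ij}|\le\max_{a\in\Sigma}|a|$.
\end{lemma}
\begin{proof}
We will collect a finite set $\Sigma_0\subset k$ containing $1$, independent of $k'$ and $\phi$. Put $c=\max_{a\in\Sigma_0}|a|$.

By compactness, there are finitely many symbols $\theta_l$ such that for all $v$ and $j$ some $\omega_j/\theta_l^m$ lies in $\cO_v$. Fix $j$ and put $f_l=\theta_l^m/\omega_j$. The $f_l$ generate the unit ideal of $k[f_1,f_2,\dots]$, since otherwise they would all lie in some $\m_v$. So $1$ is a polynomial in the $f_l$ without constant term. We put its coefficients in $\Sigma_0$. Then, for any extension of the absolute value to $K'$, there is an $l$ with
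$$|\phi(\omega_j/\theta_l^m)|\le c.$$

Choose a smooth affine model with \'etale coordinates $t_1,\dots,t_n$ vanishing at a point, on which the functions $h_i=\omega_i/(dt)^m$ are regular. We can present it by equations $u=\Psi(t,u)$, where $u$ is a tuple of further variables vanishing at the point, and $\Psi$ has no constant term and no term linear in $u$ alone. Put the coefficients of $\Psi$ in $\Sigma_0$. If $|\gamma|=1/c$, the substitution $t=\gamma^2t'$, $u=\gamma u'$ gives equations of the same form with integral coefficients. Hence the series $u(t)$ converge on the closed polydisc of any radius $\epsilon<c^{-2}$.

The Gauss norm of this polydisc gives an absolute value on $K'$ for which $|\partial f/\partial t_i|\le|f|/\epsilon$. Therefore $|\phi\theta_l/dt|\le\epsilon^{-n}$, and
$$\Big|\sum_iM_{ij}h_i\Big|=\big|\phi\omega_j/(dt)^m\big|\le c\,\epsilon^{-mn}.$$
The $h_i$ are linearly independent. So there is an $s$ such that the $M_{ij}$ are fixed $k$-linear combinations of the Taylor coefficients of $\sum_iM_{ij}h_i$ of order at most $s$. Put the coefficients of these combinations in $\Sigma_0$. Letting $\epsilon\to c^{-2}$, we obtain $|M_{ij}|\le c^N$ with $N=2+2(mn+s)$. Take $\Sigma=\{a^N:a\in\Sigma_0\}$.
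\end{proof}

\section{Finiteness for log canonical pairs}

We now pass from function fields to pairs. We say that $\omega\in\omega^m_K$ has \emph{log poles} if $\ord_E\omega\ge-m$ for every prime divisor $E$ of $K$. If $(X,\Delta)$ is log canonical, then all elements of $R_m$ have log poles. When $p=0$, forms with log poles are logarithmic by resolution and \eqref{l-snc}. In the next four statements we therefore assume that $p>0$.

The first lemma says that at valuations of rank one the two notions differ by an arbitrarily small amount. For a related use of Frobenius to control log discrepancies, see \cite{Canton17}.

\begin{lemma}\label{l-rank1}
Let $\omega\in\omega_K^m$ have log poles, let $v$ have rank one, and let $0\ne h\in\m_v$. Then $h\omega\in\m_v\Lambda_v^m$.
\end{lemma}
\begin{proof}
Write $v$ as an absolute value. If the lemma fails, then $|\theta^m/\omega|\le|h|$ for all symbols $\theta$. Extend the absolute value to a field $K_1=K(\pi)$ with $\pi^{2mn}=h$, and choose $c>1$ with $c^{np}|\pi|<1$. There is a symbol $\theta=d\log y$ such that $|\theta'/\theta|\le c$ for every symbol $\theta'$. The derivations $\delta_i=y_i\,\partial/\partial y_i$ then satisfy $|\delta_if|\le c|f|$.

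For a power $q$ of $p$, write $f=\sum_{0\le J_i<q}y^Jf_J^q$. If $q=p$, the projection to a summand is $\prod_i(1-(\delta_i-J_i)^{p-1})$, so $|y^Jf_J^p|\le c^{n(p-1)}|f|$. Iterating, we get $|y^Jf_J^q|\le c^{n(q-1)}|f|$ for all $q$.

Let $T:K\to K_1[[z_1,\dots,z_n]]$ be the Taylor homomorphism given by $y_i\mapsto y_i(1+\pi z_i)$. Modulo $(z_1^q,\dots,z_n^q)$ we have $Tf=\sum y^Jf_J^q(1+\pi z)^J$. For $I\ne0$, choose $q$ with $\max I_i<q\le p|I|$. We see that the coefficient of $z^I$ in $Tf$ has absolute value at most $(c^{np}|\pi|)^{|I|}|f|$. Thus $T$ embeds $K$ isometrically into the completion of $K_1(z)$ for the Gauss norm.

Let $L$ be the compositum of $T(K)$ and $K_1(z)$ in this completion. As a form relative to $K_1$,
$$T\omega=\varphi\,(dz)^m,\qquad\varphi=T(\omega/\theta^m)\,\pi^{mn}\prod_i(1+\pi z_i)^{-m},\qquad|\varphi|\ge|h|^{-1/2}>1.$$
Choose $a\in K_1$ with $|a|=|\varphi|^{-1}$.

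The field $L$ is finite and separable over $K_1(z)$ and lies in its completion, so it lies in its henselization. Hence its valuation ring $\cO_L$ is a localization of an \'etale $\cO_{K_1}[z]$-algebra. Descending this algebra, we find a normal finitely generated $k$-algebra $A\subset\cO_{K_1}$ with fraction field $K_1$, and an \'etale $A[z]$-algebra $B\subset\cO_L$ with fraction field $L$, such that $a\in A$ and $\varphi^{-1}\in aB$.

Since $|a|<1$, it is not a unit of $B$. Let $w$ be the prime divisor of $L$ given by a minimal prime over $aB$. Then $\varphi\notin\cO_w$. As $B$ is smooth over $A$, the valuation $w$ has a uniformizer in $K_1$. Hence $d\log f\in\sum\cO_w\,dz_i$ in $\Omega_{L/K_1}$ for every $f\in L^*$. On the other hand, $w\circ T$ is trivial or a prime divisor of $K$. Since $\omega$ has log poles, $T\omega\in\cO_w(T\theta')^m$ for some symbol $\theta'$. This gives $\varphi\in\cO_w$, a contradiction.
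\end{proof}

\begin{lemma}\label{l-almost}
Let $\omega\in\omega^m_K$ have log poles, let $v\in\Val(K)$ and $0\ne h\in\m_v$. Define $u$ by $\cO_u=\cO_v[1/h]$. If $\omega\in\Lambda^m_u$, then $h\omega\in\Lambda^m_v$.
\end{lemma}
\begin{proof}
First note that $\omega\in\Lambda_w^m$ for every Abhyankar valuation $w$. Indeed, the exponents $J_i$ at the end of \eqref{c-res} are non-negative, since $\omega$ has log poles.

Squaring $h$ and $\omega$, we may assume that $m$ is even. If $\omega\in\m_u\Lambda^m_u$ we are done, because $\m_u\subset\cO_v$. Otherwise $u$ is Abhyankar by \eqref{l-mono}. Its composite with any prime divisor of $k(u)$ is again Abhyankar. So $\res_u\omega$ has log poles, by the first remark and \eqref{l-res}.

Let $\bar v$ be the valuation of $k(u)$ induced by $v$. Since $\cO_{\bar v}[1/\bar h]=k(u)$, the element $\bar h$ lies in the maximal ideal of the rank one valuation ring containing $\cO_{\bar v}$. This ideal is contained in $\cO_{\bar v}$. By \eqref{l-rank1}, $\bar h\res_u\omega\in\cO_{\bar v}\bar\theta^m$ for a symbol $\bar\theta$ of $k(u)$. By \eqref{e-res}, $\bar\theta$ is the residue of a symbol $\theta$, which then generates $\Lambda_u$. Thus $h\omega/\theta^m$ lies in $\cO_u$ and has residue in $\cO_{\bar v}$. So it lies in $\cO_v$.
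\end{proof}

As a consequence, the hypothesis of \eqref{t-field} only has to be checked on the generic fiber of the map given by $V$.

\begin{prop}\label{p-generic}
Let $0\ne V\subset\omega_K^m$ be a finite dimensional space of forms with log poles, preserved by $\Gamma\subset\Aut(K/k)$. Let $F\subset K$ be the field generated by the ratios of elements of $V$. If $V\subset\Lambda_v^m$ for all $v$ trivial on $F$, then $\Gamma$ has finite image in $\GL(V)$.
\end{prop}
\begin{proof}
Let $Y=\operatorname{Proj}\bigoplus_NV^N$, whose function field is $F$. The set $\mathcal B=\{v:V\not\subset\Lambda_v^m\}$ is closed and $\Gamma$-invariant. No element of $\mathcal B$ is centered at the generic point of $Y$. By compactness, the closure $Z\subset Y$ of the set of their centers is a proper subset. Let $V'\subset V^N$, $N>0$, be a nonzero graded piece of the ideal of $Z$. It is $\Gamma$-invariant.

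We claim that $V'$ consists of logarithmic forms. It is enough to consider $v\in\mathcal B$. Choose $\omega\in V$ generating $\cO_vV$, and $h\omega^N\in V'$ generating $\cO_vV'$. Then $h\in\m_v$, because $v$ is centered in $Z$. The valuation ring $\cO_u=\cO_v[1/h]$ is centered outside $Z$, so $\omega\in\Lambda_u^m$. By \eqref{l-almost}, $h\omega^N\in\Lambda_v^{mN}$, as claimed.

The same argument applies to the next graded piece, which contains $V'\cdot V$. By \eqref{t-field}, a subgroup of finite index in $\Gamma$ is trivial on $V'$ and on $V'\cdot V$. It is then trivial on $V$.
\end{proof}

For $F$-pure pairs we use the Cartier operator $C:\omega_K\to\omega_K$. Let $q=p^e$. Every nonzero $p^{-e}$-linear map $K\to K$ has the form
$$\phi_\sigma(f)=C^e(f\alpha^q/\sigma)/\alpha,\qquad 0\neq\sigma\in\omega_K^{q-1},$$
where the right hand side does not depend on $0\ne\alpha\in\omega_K$. Sharp $F$-purity of $(X,\Delta)$ at a point means that there are $q$ and $\sigma$ such that $\phi_\sigma(1)=1$ and $-\dv\sigma\ge(q-1)\Delta$ near that point.

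\begin{lemma}\label{l-fpure}
If $\phi_\sigma(1)=1$, then $\sigma$ is logarithmic.
\end{lemma}
\begin{proof}
Write $\sigma=\eta^{q-1}$ with $\eta\in\omega_{K'}$, where $K'/K$ is a cyclic extension of degree prime to $p$. Then $C^e\eta=\eta$. For $\lambda\in\mathbb F_q$ the form $\sum_{i=0}^{e-1}C^i(\lambda\eta)$ is fixed by $C$. By independence of characters, $\eta$ is a $k$-linear combination of these forms. By a theorem of Kato, every form fixed by $C$ is a sum of symbols (cf. \cite[\S1]{Kato82}). So $\eta$ is logarithmic.

It remains to descend to $K$. Let $w$ be an extension of $v\in\Val(K)$ to $K'$. It suffices to show that $d\log y$ lies in the $\cO_w$-span of $d\log K^*$ for every $y\in K'^*$. Then $\eta\in\cO_w\theta$ for a symbol $\theta$ of $K$, and $\sigma/\theta^{q-1}\in\cO_w\cap K=\cO_v$.

We may assume that $K'=K(t)$ has prime degree $\ell\ne p$, with $t^\ell=a\in K$. Suppose that $v(a)$ is not divisible by $\ell$ in the value group. Then the nonzero terms of $y=\sum_{i<\ell}c_it^i$ have distinct values, and
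$$d\log y=\sum_i\frac{c_it^i}{y}\Big(d\log c_i+\frac i\ell\,d\log a\Big)$$
has the required form. Otherwise we may take $a$ to be a unit. Then $\cO_w$ is a localization of an \'etale $\cO_v$-algebra and has the same value group. So we may assume that $y$ is a unit, and then $d\log y\in\cO_w\,d\cO_v$. We conclude using $dx=x\,d\log x$.
\end{proof}

\begin{proof}[Proof of \eqref{t-main}]
Let $K=k(X)$. The fraction field of $\bigoplus R_m$ is a subfield of a rational function field in one variable over $K$. So it is generated by finitely many of the $R_m$, and it suffices to treat each $R_m$ separately. If $p=0$, then (1) holds, so in the other cases we may assume that $p>0$.

In case (1), let $Y\to X$ be a log resolution, and let $D$ be the support of the crepant boundary on $Y$. Then $R_m\subset H^0(Y,\cO_Y(m(K_Y+D)))$. These forms are logarithmic by \eqref{l-snc}, so \eqref{t-field} applies.

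In case (2), we may assume that $R_m\ne0$. Choose $m'$ such that $R_{m'}$ defines a map whose image has dimension $\kappa(X,\Delta)$. Since $R_m\cdot R_{m'}\subset R_{m+m'}$, it suffices to treat $V=R_{m'}$ and $V=R_{m+m'}$. For these spaces, the extension $K/F$ of \eqref{p-generic} has transcendence degree at most $3$. Let $0\neq\omega\in V$. Log resolutions exist in dimension at most $3$ over fields finitely generated over $k$ (cf. \cite{CP}). So $K/F$ has a regular projective model on which $\dv\omega$ has simple normal crossing support. As $k$ is perfect, this model and divisor spread out to a log smooth pair over $k$. By \eqref{l-snc}, the hypothesis of \eqref{p-generic} holds.

In case (3), let $\omega\in R_m$ and $v\in\Val(K)$. Choose $q$ and $\sigma$ as above at the center of $v$. Then $\omega^{q-1}/\sigma^m$ is regular there. By \eqref{l-fpure}, $\sigma\in\cO_v\theta^{q-1}$ for a symbol $\theta$. Hence $(\omega/\theta^m)^{q-1}\in\cO_v$, and $\omega\in\Lambda_v^m$. So \eqref{t-field} applies.

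In case (4), let $\omega\in R_m$. If $v$ is centered outside $H$, then $\omega\in\Lambda^m_v$ by \eqref{l-snc}. Otherwise choose $h\in K^*$ with $\dv h=lH-H'$, where $l>0$ and $H'\ge0$ avoids the center of $v$. Choose $N$ with $Nm\epsilon\ge l$. Then $\omega'=\omega^N/h$ has log poles, since $(X,\Delta+\epsilon H)$ is log canonical. The valuation ring $\cO_u=\cO_v[1/h]$ is centered outside $H$, so $\omega'\in\Lambda_u^{mN}$ by \eqref{l-snc}. By \eqref{l-almost}, $\omega^N=h\omega'\in\Lambda_v^{mN}$. Thus $\omega$ is logarithmic, and \eqref{t-field} applies again.
\end{proof}

\begin{proof}[Proof of \eqref{c-open}]
By \eqref{l-snc}, $H^0(X,\cO_X(m(K_X+D)))$ is the space of logarithmic forms which are regular on $X\setminus D$. Proper birational self-maps of $X\setminus D$ preserve both conditions. So the result follows from \eqref{t-field}.
\end{proof}

\end{document}
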